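# Static collisionless equilibria with no symmetry axis and no mirror plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compactly supported static solutions of the gravitational Vlasov–Poisson system whose only nontrivial spatial symmetry is $x\mapsto -x$. This answers a question of Tremaine. We also construct such solutions of the Einstein–Vlasov system. They are regular, asymptotically flat, and have exactly one Killing field. In both theories they bifurcate from the usual isotropic equilibria, including King models, and there are $C^\infty$ examples.

## 1. Introduction

### 1.1 The equations

A *static solution of the Vlasov–Poisson system* (VP) is a pair $(f,U)$. The function $f(x,p)\ge0$ on $\mathbb R^3\times\mathbb R^3$ is even in $p$ and constant along the Hamiltonian flow of $E=\frac12|p|^2+U(x)$, and
$$\Delta U=4\pi\rho,\qquad \rho=\int f\,d^3p,\qquad U(\infty)=0 .$$

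A *static solution of the Einstein–Vlasov system* (EV) consists of an asymptotically flat metric $\mathbf g=-N^2dt^2+\gamma$ on $\mathbb R\times\mathbb R^3$ and a function $f\geq 0$ on $T^*\mathbb R^3$. The function $f$ is even in $p$ and constant along the Hamiltonian flow of $E=N(1+|p|_\gamma^2)^{1/2}$, and
$$\operatorname{Ein}(\mathbf g)=8\pi T,\qquad T_{\mu\nu}=\int f\,p_\mu p_\nu\,\frac{d^3p}{(1+|p|_\gamma^2)^{1/2}} .$$
Here $p_t=-E$, and $d^3p$ refers to a $\gamma$-orthonormal frame.

### 1.2 What was known

For VP, spherical equilibria are classical [5]. Rein [17] and Schulze [20] constructed axisymmetric ones. Non-axisymmetric rigidly rotating configurations exist [6], but they are not static. Static triaxial models have been built numerically since the work of Schwarzschild [21], and they have three mirror planes.

Tremaine asked in 1993 whether isolated static equilibria with fewer symmetries than these exist. An, Evans and Sanders [2, §§1, 6] record this as an outstanding open problem and write that they suspect the answer is negative.

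For EV, the least symmetric isolated equilibria known are axisymmetric. Andréasson, Kunze and Rein [4] constructed them near Newtonian states, and Jabiri [10] constructed them near Kerr. See the survey [1]. Static spacetimes without spatial symmetry are known for elastic matter [3], whereas static fluid stars are spherical under general hypotheses [12].

To my knowledge, in neither VP nor EV had a compactly supported static solution without an axis of rotational symmetry been proved to exist. The obstacle is that without symmetry the only evident conserved quantity is $E$, and $f=F(E)$ behaves like a fluid.

### 1.3 Results

A *background* is a nontrivial spherically symmetric static solution with a regular centre, matter in a ball of finite radius $r_*$, and $f_0=F(E)$. We require $F$ to be continuous, zero for $E\ge E_*$, and positive and real-analytic for $E<E_*$.

Backgrounds exist by [14, 15]. Write $F=\phi(E_*-E)$ for VP and $F=\phi(1-E/E_*)$ for EV. One may take the King profile $\phi(s)=(e^s-1)_+$ or $\phi(s)=s_+^k$ with $0<k<3/2$. The depth of the potential well is arbitrary, so the EV backgrounds need not be close to Newtonian.

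Fix lines $\ell_1,\dots,\ell_n$ through the origin and put
$$\Gamma=\{O\in O(3): O\ell_i=\ell_i\text{ for all }i\}.$$

**Theorem 1.** *For every VP background $(f_0,U_0)$ there are compactly supported static solutions $(f_\varepsilon,U_\varepsilon)$, $|\varepsilon|<\varepsilon_0$, with the following properties.*

1. *They equal the background outside $n$ disjoint solid tori contained in $\{r<r_*\}$.*
2. *$f_\varepsilon=F(E)+f^1_\varepsilon$, where $E$ is the energy for $U_\varepsilon$. Both $f^1_\varepsilon$ and $U_\varepsilon-U_0$ are smooth and tend to $0$ in $C^\infty$ as $\varepsilon\to0$.*
3. *For $\varepsilon\ne0$, the group of Euclidean motions preserving the density $\rho_\varepsilon$ is exactly $\Gamma$.*

**Theorem 2.** *For every EV background $(f_0,N,\gamma_0)$ there are static solutions $(f_\varepsilon,N,\gamma_\varepsilon)$, $|\varepsilon|<\varepsilon_0$, satisfying 1 and 2 with $\gamma$ in place of $U$. For $\varepsilon\neq0$, the group of isometries of $\gamma_\varepsilon$ preserving $N$ is exactly $\Gamma$. If moreover two of the lines are distinct, every Killing field of the spacetime is a constant multiple of $\partial_t$.*

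Two orthogonal lines give the triaxial group $(\mathbb Z_2)^3$. Two oblique lines give exactly one mirror plane. Three lines that span $\mathbb R^3$ and are pairwise non-orthogonal give $\Gamma=\{\pm I\}$, because $O$ must act on all three by the same sign. So **Tremaine's question has a positive answer, in Newtonian gravity and in general relativity.**

If $F$ is $C^\infty$, so are the solutions, and such backgrounds exist. Indeed, $E_*-U_0$ (for EV, $\log(E_*/N)$) solves a radial initial value problem determined by $\phi$ and its central value. The radius is finite exactly when this strictly decreasing function becomes negative [14]. That happens for $\phi(s)=s_+$. By continuous dependence it also happens for $\phi(s)=s_+e^{-c/s}$ with small $c>0$.

The asymmetry we produce is small and internal: the exterior field is exactly Keplerian or Schwarzschild. We do not decide whether the symmetry $x\mapsto-x$ can be removed, or whether the exterior field can be non-axisymmetric.

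### 1.4 Method

The starting point is the idea of Jabiri [9]. One takes a function of conserved quantities that is supported on a compact set of stably trapped orbits. One multiplies it by a spatial cut-off that selects a single connected component of its support. The product still solves the Vlasov equation. Related devices appear in [16, 19].

We observe that the quantities need only be conserved *on the selected component*. Matter trapped in a thin torus can therefore use the angular momentum about the axis of that torus, whatever the field does elsewhere. Different tori can have different axes, provided that each leaves the field outside itself exactly unchanged.

To arrange this, we prescribe a compactly supported change of the field and solve for $f$. Recovering $f(E,L)$ by analytic continuation is an idea of Lynden-Bell [11] and of Hunter and Qian [8]. Lemma 4 is a local version that preserves compact support. In general relativity the change of field cannot be prescribed freely, and Sections 4 and 5 construct it.

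## 2. Matter trapped in a thin torus

### 2.1 Stable circular orbits

In VP the density of $F(E)$ is $\rho_F(U)$, where
$$\rho_F(u)=4\pi\sqrt2\int_u^{E_*}F(E)\sqrt{E-u}\,dE .$$
This is analytic for $u<E_*$. To see it, split the integral at some $E_1\in(u,E_*)$ and substitute $E=u+s(E_1-u)$ in the first part.

In EV, $F(E)$ has a perfect-fluid stress tensor. Its density and pressure depend only on $N$, not on $\gamma$, and are analytic for $N<E_*$ for the same reason. The radial field equations then show that every background is analytic for $0<r<r_*$.

In EV we use the area radius $r$ and set $\nu=\log N$. The background satisfies
$$\gamma_0=\frac{dr^2}{1-2m/r}+r^2d\Omega^2,\qquad m'=4\pi r^2\rho_0,\qquad \nu'=\frac{m+4\pi r^3P_0}{r(r-2m)}>0. \tag{1}$$

Fix an axis, with polar coordinates $(r,\theta,\varphi)$. Put $z=\cos\theta$, $X=r\sin\theta$, $L=p_\varphi$ and $\lambda=L^2$. Let $\Pi$ be the meridian half-plane. We treat both theories together by setting
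$$(\mathcal E,u,\omega)=\Big(E,\;U,\;\frac1{2X^2}\Big)\ \text{ in VP},\qquad (\mathcal E,u,\omega)=\Big(E^2,\;N^2,\;\frac{N^2}{X^2}\Big)\ \text{ in EV}.$$
If $p_\Pi$ is the meridional part of $p$, then $\mathcal E-u-\lambda\omega$ equals $\frac12|p_\Pi|^2$ in VP and $N^2|p_\Pi|^2$ in EV. In particular it is nonnegative.

Call $r_0\in(0,r_*)$ *admissible* if the background has the following properties.

- For some $\lambda_0>0$, the function $u+\lambda_0\omega$ has a nondegenerate minimum at the point $o=(r_0,\pi/2)\in\Pi$. We call the minimum value $\mathcal E_0$.
- The corresponding circular orbit has energy less than $E_*$.
- In EV, with $w=rN$ and $\nu$ regarded as a function of $w$,
$$\mathcal D:=w\,\nu_{ww}+\Big(1-\frac{N^2}{|dw|_{\gamma_0}^2}\Big)\nu_w\ne0\quad\text{at }r_0. \tag{2}$$

**Lemma 3.** *All sufficiently small radii are admissible.*

*Proof.* The point $(r,\pi/2)$ is critical for $u+\lambda\omega$ when $\lambda=\lambda_c(r)$. Here $\lambda_c=r^3U_0'$ in VP and $\lambda_c=r^3\nu'/(1-r\nu')$ in EV. The Hessian in $(r,z)$ is diagonal. Its $zz$ entry is positive and its $rr$ entry is $-\omega_r\lambda_c'$.

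By (1), both $\nu'/r$ and $\nu''$ tend to $c=4\pi(\rho_0(0)/3+P_0(0))>0$ as $r\to0$. The same holds for $U_0$, with $c=4\pi\rho_0(0)/3$. Hence $\lambda_c>0$, $\lambda_c'>0$ and $\omega_r<0$ for small $r$. The energy of the orbit tends to $U_0(0)$ or $N(0)$, which is less than $E_*$.

Finally $\nu_w=O(r)$, $\nu_{ww}\to c/N(0)^2$ and $|dw|\to N(0)$. Thus $\mathcal D/r\to c/N(0)>0$. ∎

### 2.2 A conserved quantity that confines orbits

Fix an admissible $r_0$. For $\kappa>0$ define functions on $\Pi$ by
$$\tau=\kappa(\omega-\omega(o)),\qquad \sigma=u+\lambda_0\omega-\mathcal E_0-\tau^2 .$$
Fix $\kappa$ so small that $\sigma$ still has a nondegenerate minimum, equal to $0$, at $o$. For small $\delta_0$, the component $D$ of $\{\sigma<\delta_0^2\}$ containing $o$ is a small disc. On it, $|\tau|\le C_0\sqrt\sigma$ for some constant $C_0$. Let $\mathcal T\subset\mathbb R^3$ be the solid torus swept out by $D$.

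A function on $D$ is *even* if it is invariant under $z\mapsto-z$. An even analytic function is analytic in $(r,z^2)$. The Jacobian of $(u,\omega)$ with respect to $(r,z^2)$ is nonzero. Hence **every even analytic function is, near $o$, a convergent power series in $(\sigma,\tau)$.**

On phase space define
$$\hat\tau=-\frac{\lambda-\lambda_0}{2\kappa},\qquad \hat\sigma=\mathcal E-\mathcal E_0-\omega(o)(\lambda-\lambda_0)+\hat\tau^2 .$$
These are functions of $E$ and $L^2$, and $d\lambda\,d\mathcal E=2\kappa\,d\hat\tau\,d\hat\sigma$. Expanding the square gives
$$\hat\sigma-\sigma-(\hat\tau-\tau)^2=\mathcal E-u-\lambda\omega\ \ge 0. \tag{3}$$

Let $\delta<\delta_0$, and let $\Psi$ be smooth on $[0,\infty)\times\mathbb R$ with support in $\{\hat\sigma\le\delta^2,\ |\hat\tau|\le(C_0+2)\delta\}$. Consider
$$\mathbf 1_{\mathcal T}(x)\,\Psi(\hat\sigma,\hat\tau). \tag{4}$$
By (3), its support lies over the compact subset $\{\sigma\le\delta^2\}$ of $\mathcal T$. So (4) is smooth, compactly supported and even in $p$. It solves the Vlasov equation whenever the field is static and is axisymmetric *in $\mathcal T$*, because $E$ and $L$ are conserved there.

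On the support of (4), $(\lambda,\mathcal E)$ is within $O(\delta)$ of $(\lambda_0,\mathcal E_0)$. We always take $\delta$ so small that
$$\lambda\text{ and }F(E)\text{ are bounded below by positive constants on this support.} \tag{5}$$

### 2.3 Prescribing a velocity moment

Let $\mathcal G_\delta$ be the space of smooth functions $g(\sigma,\tau)$ on $[0,\infty)\times\{\tau\in\mathbb C:|\tau|<(C_0+3)\delta\}$ that are holomorphic in $\tau$, real for real $\tau$, and zero for $\sigma\ge\delta^2$. Convergence in $\mathcal G_\delta$ means locally uniform convergence of all derivatives. No analyticity in $\sigma$ is required.

**Lemma 4.** *Let $d\in\{0,1\}$. There is a linear map $g\mapsto\Psi$ from $\mathcal G_\delta$ to real functions $\Psi$ as in (4), continuous into $C^\infty$, such that*
$$\iint\Psi(\hat\sigma,\hat\tau)\,\big(\hat\sigma-\sigma-(\hat\tau-\tau)^2\big)_+^d\,d\hat\sigma\,d\hat\tau=g(\sigma,\tau) \tag{6}$$
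*for $\sigma\ge0$ and real $|\tau|\le C_0\delta$. Here $(\cdot)_+^0$ is the Heaviside function.*

*Proof.* Choose $\chi\in C_c^\infty(\{|\hat\tau|<(C_0+2)\delta\})$ equal to $1$ for $|\hat\tau|\le(C_0+1)\delta$. Put $g^*=(-\partial_\sigma)^{d+2}g$ and
$$\Psi(\hat\sigma,\hat\tau)=\frac{\chi(\hat\tau)}\pi\int_{-\delta}^{\delta}g^*(\hat\sigma+y^2,\hat\tau+iy)\,dy .$$
This function is smooth, has the required support and depends continuously on $g$. The substitution $y\mapsto-y$ shows that it is real.

In (6) substitute $\hat\tau=\tau+y'$ and $\hat\sigma=\sigma+s+y'^2$. Only $|y'|\le\delta$ contributes, and there $\chi=1$. The left side becomes
$$\frac1\pi\int_0^\infty s^d\iint_{y^2+y'^2\le\delta^2} g^*\big(\sigma+s+y^2+y'^2,\ \tau+y'+iy\big)\,dy\,dy'\,ds .$$
Use polar coordinates in $(y',y)$ and the mean value property in the holomorphic variable. The result is
$$\int_0^\infty s^d\int_0^\infty g^*(\sigma+s+s',\tau)\,ds'\,ds=g(\sigma,\tau).\qquad∎$$

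At points of $D$ with $\sigma>\delta^2$, the left side of (6) vanishes. So (6) holds on all of $D$, with $g$ extended by zero.

We now compute the relevant moments. In VP, integration over the direction of $p_\Pi$ turns $d^3p$ into $2\pi X^{-1}dE\,dL$. Summing over both signs of $L$ and using (3) and (6) with $d=0$, we find that
$$f^1=\frac{|L|}{4\pi\kappa}\mathbf 1_{\mathcal T}\Psi\quad\text{has density}\quad \frac{g}{X}. \tag{7}$$

In EV, let $\gamma=h+X^2d\varphi^2$ on $\mathcal T$, where $h$ is any metric on $D$. Then $d^3p/(1+|p|^2)^{1/2}$ becomes $2\pi(NX)^{-1}dE\,dL$. The meridional stress of a function $f^1$ of $(E,L^2)$ is $P^1h$, where
$$P^1=\frac{\pi}{2N^3X}\iint\frac{f^1}{E|L|}\,(\mathcal E-u-\lambda\omega)_+\,d\lambda\,d\mathcal E .$$
Using (6) with $d=1$, we find that
$$f^1=\frac{E|L|}{\pi\kappa}\mathbf 1_{\mathcal T}\Psi\quad\text{has meridional pressure}\quad P^1=\frac{g}{N^3X}. \tag{8}$$
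By (5), the functions $f^1$ in (7) and (8) are smooth solutions of the Vlasov equation. They need not be nonnegative.

## 3. Proof of Theorem 1

**One torus.** Write $\sigma_0$ for the function $\sigma$ of the background. Take a small $\delta$ and any nonzero $\psi\in C_c^\infty((0,\delta^2))$. Define
$$U_\varepsilon=U_0+\varepsilon\,\mathbf 1_{\mathcal T}\,\psi(\sigma_0).$$
Keep the constants $\lambda_0,\mathcal E_0,\kappa$. For the new potential, $\tau$ is unchanged and $\sigma=\sigma_0+\varepsilon\psi(\sigma_0)$. For small $\varepsilon$, the map $\sigma_0\mapsto\sigma$ is a diffeomorphism of $[0,\infty)$ equal to the identity outside $(0,\delta^2)$. Thus $\sigma\geq0$ on $D$, the set $\{\sigma\le\delta^2\}$ is unchanged, and $|\tau|\le C_0\delta$ on it. The conclusions (3)–(7) therefore hold for $U_\varepsilon$.

The density still needed after including $F(E)$ is
$$\rho^1=\frac{\Delta U_\varepsilon}{4\pi}-\rho_F(U_\varepsilon)=\frac\varepsilon{4\pi}\big(\psi''|\nabla\sigma_0|^2+\psi'\Delta\sigma_0\big)+\rho_F(U_0)-\rho_F(U_0+\varepsilon\psi).$$
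The functions $X$, $U_0$, $|\nabla\sigma_0|^2$ and $\Delta\sigma_0$ are even and analytic, so they are power series in $(\sigma_0,\tau)$. The function $\rho_F$ is analytic, and $\sigma_0$ is a smooth function of $\sigma$ alone. Hence, for $\delta$ small and fixed,
$$X\rho^1=g_\varepsilon(\sigma,\tau),\qquad g_\varepsilon\in\mathcal G_\delta,\qquad g_\varepsilon\to0\ \text{ as }\varepsilon\to0 .$$

Let $f^1_\varepsilon$ be given by (7). Then $f_\varepsilon=F(E)+f^1_\varepsilon$ solves the Vlasov equation and has density $\Delta U_\varepsilon/4\pi$. By (5), it is nonnegative for small $\varepsilon$.

**Several tori.** Choose $n$ distinct admissible radii, and make this modification at the $i$-th radius about the axis $\ell_i$. Take the tori thin enough to lie in disjoint spherical shells. Each modification changes neither $f$ nor $U$ outside its own torus, and the equations are local in $x$. So the modifications can be made simultaneously. This proves 1 and 2.

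**Symmetries.** Each modification is invariant under the stabiliser of its axis in $O(3)$, so $\Gamma$ preserves the solution.

Conversely, a motion $O$ preserving $\rho_\varepsilon$ preserves $U_\varepsilon$. Far away $U_\varepsilon=-M/r$ with $M>0$, so $O\in O(3)$. In the $i$-th shell, $U_\varepsilon-U_0$ is then invariant under rotations about both $\ell_i$ and $O\ell_i$. If these lines differed, the rotations would generate $SO(3)$ and the function would be radial. But it vanishes on $\ell_i$ and is not identically zero in the shell. Hence $O\in\Gamma$. ∎

## 4. Reduction of the Einstein equations

In $\mathcal T$ we look for a metric
$$\mathbf g=-N^2dt^2+h+X^2d\varphi^2 .$$
We keep the background functions $N$ and $X$ and vary only the metric $h$ on $D$. Then $u,\omega,\sigma,\tau$ do not change.

Put $W=NX$, so that $dW\ne0$ on $D$. Any $h$ can be written as
$$h=e^{-2\nu}\big(e^{2a}dW^2+e^{-2a}\vartheta^2\big)$$
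with a function $a$ and a one-form $\vartheta$. Define $q$, $j$ and $\zeta$ by
$$d\nu=q\,dW+j\,\vartheta,\qquad \zeta=e^{4a}j^2 .$$
The next lemma generalises the quadratures for Weyl's vacuum metrics.

**Lemma 5.** *Suppose that*
$$d\vartheta=2W(q^2-\zeta)\,dW\wedge\vartheta,\qquad da\wedge dW=2Wq\,d\nu\wedge dW. \tag{9}$$
*Then there are functions $\rho,P,Q$ on $D$ with*
$$\operatorname{Ein}(\mathbf g)=8\pi\big(\rho N^2dt^2+Ph+QX^2d\varphi^2\big),\qquad 16\pi WP=\Delta_hW. \tag{10}$$
*The background satisfies (9).*

*Proof.* For this doubly warped product, the mixed components of the Einstein tensor vanish. Its meridional block is
$$-\frac{\nabla^2N}N-\frac{\nabla^2X}X+\Big(\frac{\Delta N}N+\frac{\Delta X}X+\frac{\langle dN,dX\rangle}{NX}\Big)h,$$
with all operators taken with respect to $h$. The trace of this block is $\Delta W/W$. So (10) holds exactly when
$$B:=X\nabla^2N+N\nabla^2X=\nabla^2W-d\nu\otimes dW-dW\otimes d\nu+2W\,d\nu\otimes d\nu$$
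is a multiple of $h$.

Let $Y_1,Y_2$ be the orthonormal frame dual to $e^{a-\nu}dW$ and $e^{-a-\nu}\vartheta$. Put $A=e^{\nu-a}$, and define $c$ by $d\vartheta=c\,dW\wedge\vartheta$. Then
$$\nabla W=AY_1,\qquad Y_1\nu=Aq,\qquad (Y_2\nu)^2=A^2\zeta,\qquad \operatorname{div}_hY_1=cA-Y_1(a+\nu).$$
We have $\nabla^2W(Y_i,Y_1)=Y_iA$ and $\nabla^2W(Y_2,Y_2)=A\operatorname{div}_hY_1$. Therefore
$$B_{11}-B_{22}=A^2\big(2W(q^2-\zeta)-c\big),\qquad B_{12}=A\,(2Wq\,Y_2\nu-Y_2a).$$
These vanish exactly when (9) holds. The background has isotropic pressure, so it satisfies (9). ∎

The same computation gives
$$\Delta_hW=cA^2-2A\,Y_1a. \tag{11}$$

**Coordinates.** Near $o$ we can write
$$\sigma=(W-W(o))^2b_1(W)+z^2b_2(W,z^2)$$
with $b_1,b_2$ positive and analytic. Put $\xi=(W-W(o))\sqrt{b_1}$ and $\eta=z\sqrt{b_2}$. After shrinking $D$, these are analytic coordinates, and
$$\sigma=\xi^2+\eta^2,\qquad W=W(\xi),\qquad W'>0 .$$
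Even analytic functions are power series in $(\sigma,\xi)$. Subscripts $\sigma,\xi$ will denote partial derivatives in these two variables. The symbols $\partial_\xi,\partial_\eta$ and $\operatorname{div}$ refer to the Euclidean $(\xi,\eta)$-plane. The Jacobian of $(W,\nu)$ with respect to $(r,z^2)$ is nonzero, so $\nu_\sigma(o)\ne0$.

We take $a$ even and write
$$\vartheta=\alpha\,d\eta-\eta\beta\,d\xi,\qquad J=\alpha\,\partial_\xi+\eta\beta\,\partial_\eta,$$
with $\alpha,\beta$ even. The background has this form with analytic $\alpha_0,\beta_0,a_0$, and we choose the sign of $\vartheta$ so that $\alpha_0>0$. Since $\vartheta(J)=0$,
$$q=\frac{J\nu}{JW}=\frac{\alpha(\nu_\xi+2\xi\nu_\sigma)+2(\sigma-\xi^2)\beta\nu_\sigma}{W'\alpha},\qquad \zeta=\frac{4e^{4a}(\sigma-\xi^2)\nu_\sigma^2}{\alpha^2}.$$
The system (9) becomes
$$\operatorname{div}J=2WW'\alpha\,(q^2-\zeta),\qquad a_\sigma=2Wq\,\nu_\sigma, \tag{12}$$
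where
$$\operatorname{div}J=\alpha_\xi+2\xi\alpha_\sigma+\beta+2(\sigma-\xi^2)\beta_\sigma . \tag{13}$$
The right sides of (12) contain no derivatives of the unknowns. They involve $\beta$ only through $(\sigma-\xi^2)\beta$. By (10) and (11),
$$16\pi WP=e^{2\nu-2a}\,\frac{\operatorname{div}J-2Ja}{W'\alpha}. \tag{14}$$

## 5. Compactly supported deformations of the metric

Fix $K\ge2$ and put $b=K\delta$, with $\delta$ so small that $b\le1$. Let $H$ be the Banach algebra of real power series $\sum c_l\xi^l$ with norm $\sum|c_l|b^l$.

Let $\mathcal A$ be the space of continuous maps $[0,\infty)\ni\sigma\mapsto g(\sigma,\cdot)\in H$ that vanish for $\sigma\ge\delta^2$, with the supremum norm. Products of these spaces carry the maximum norm. Let $\mathcal A^\infty$ consist of the $C^\infty$ maps in $\mathcal A$, with convergence of all derivatives. An element of $\mathcal A^\infty$ defines a smooth even function on $D$, supported in $\{\sigma\le\delta^2\}$.

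**Proposition 6.** *For every sufficiently small $\delta$ there are solutions $(\alpha,\beta,a)$ of (12), indexed by small $\varepsilon$, with the following properties.*

- *The differences $\alpha-\alpha_0$, $\beta-\beta_0$ and $a-a_0$ lie in $\mathcal A^\infty$ and tend to $0$ there as $\varepsilon\to0$.*
- *For $\varepsilon\ne0$, we have $e^{-a}\alpha\ne e^{-a_0}\alpha_0$ at some point of $\{\eta=0\}$.*

*Proof.* Constants in $O(\cdot)$ may depend on $K$ but not on $\delta$.

**Step 1: inverting the divergence up to one scalar.** Define $\mathsf S:H\to H$ by
$$\mathsf S1=\mathsf S\xi=0,\qquad \mathsf S\xi^l=\tfrac{l-1}l\,\xi^{l-2}\quad(l\ge2).$$
Then $\|\sigma\mathsf S\|\le\delta^2/b^2\le\frac14$ for $\sigma\le\delta^2$. Fix $\chi_0\in C_c^\infty((0,\delta^2))$ with $0\le\chi_0\le2\delta^{-2}$ and $\int\chi_0=1$. For $g\in\mathcal A$ put
$$\tilde g=(1-\sigma\mathsf S)^{-1}g=\sum_l\tilde g_l(\sigma)\xi^l,\qquad I[g]=\int_0^{\delta^2}\tilde g_0\,d\sigma,$$
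$$g^\sharp=\sum_{l\ge1}\frac{\tilde g_l}{l}\,\xi^{l-1},\qquad g^\flat(\sigma)=\frac12\int_0^1\big(\tilde g_0-I[g]\chi_0\big)(s\sigma)\,ds .$$
The function $g^\flat$ vanishes for $\sigma\ge\delta^2$, because $\tilde g_0-I[g]\chi_0$ has integral zero. Define
$$\alpha[g]=(\xi^2-\sigma)g^\sharp+\xi g^\flat,\qquad \beta[g]=\xi g^\sharp+g^\flat .$$
For $g\in\mathcal A^\infty$, formula (13) shows that the corresponding vector field has divergence
$$\xi g^\sharp+(\xi^2-\sigma)g^\sharp_\xi+2(\sigma g^\flat)_\sigma=(\tilde g-\tilde g_0-\sigma\mathsf S\tilde g)+(\tilde g_0-I[g]\chi_0)=g-I[g]\chi_0 . \tag{15}$$

Define $\Lambda:\mathcal A^2\to\mathcal A^3$ by
$$\Lambda(g_1,g_2)=\Big(\alpha[g_1],\ (\sigma-\xi^2)\beta[g_1],\ -\int_\sigma^\infty g_2\Big).$$
We have $\|\tilde g\|\le2\|g\|$, $\|g^\sharp\|\le2\|g\|/b$ and $\|g^\flat\|\le3\|g\|$. Also $\|\sigma-\xi^2\|_H\le2b^2$ for $\sigma\leq\delta^2$. These bounds and the Leibniz rule give, for every $k\ge0$,
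$$\|\partial_\sigma^k\Lambda g\|\le10\,b\,\|\partial_\sigma^kg\|+C_{k,\delta}\sum_{i<k}\|\partial_\sigma^ig\| . \tag{16}$$
The leading constant does not depend on $k$.

**Step 2: a contraction.** Use the unknown
$$v=\big(\alpha-\alpha_0,\ (\sigma-\xi^2)(\beta-\beta_0),\ a-a_0\big).$$
Let $\mathcal N(v)=(\mathcal N_1,\mathcal N_2)$ be the right sides of (12) minus their background values. This is a fixed convergent power series in $(\sigma,\xi,v)$ that vanishes at $v=0$.

Since $H$ is a Banach algebra, there are $c_1,C_1>0$, independent of small $\delta$, such that $\mathcal N$ maps $\{\|v\|\le c_1\}\subset\mathcal A^3$ smoothly into $\mathcal A^2$ with $\|D\mathcal N\|\le C_1$. We take $c_1$ small enough that $\alpha$ stays away from zero, and $\delta$ small enough that $10bC_1\le\frac12$.

Fix nonzero, nonnegative $\psi_1^*,\psi_2^*\in C_c^\infty((0,1))$ with disjoint supports, and put $\psi_i(\sigma)=\psi_i^*(\sigma/\delta^2)$. The divergence-free field $\partial_\eta(\eta\psi_i)\,\partial_\xi-\partial_\xi(\eta\psi_i)\,\partial_\eta$ has coefficients
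$$\alpha^i=\psi_i+2(\sigma-\xi^2)\psi_i',\qquad \beta^i=-2\xi\psi_i' .$$
Put $v^i=(\alpha^i,(\sigma-\xi^2)\beta^i,0)$. Then $\|v^i\|=O(1)$.

For small $(\varepsilon,s)$, the contraction principle gives a unique solution in the ball of
$$v=\varepsilon v^1+sv^2+\Lambda\mathcal N(v). \tag{17}$$
It is a $C^1$ function of $(\varepsilon,s)$ and vanishes at $(0,0)$.

To prove smoothness in $\sigma$, consider the Picard iterates $v^{(l)}$ starting from $0$. They lie in $(\mathcal A^\infty)^3$. Suppose their derivatives of order less than $k$ are bounded uniformly in $l,\varepsilon,s$. The chain rule and (16) give
$$\|\partial_\sigma^kv^{(l+1)}\|\le\tfrac12\|\partial_\sigma^kv^{(l)}\|+C'_{k,\delta}.$$
By induction, derivatives of every order are uniformly bounded. Interpolation with the convergence in $\mathcal A^3$ shows that $v\in(\mathcal A^\infty)^3$. It also shows that $v\to0$ in this space as $(\varepsilon,s)\to0$.

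Define $\alpha$ and $a$ from $v$, and put $\beta=\beta_0+\varepsilon\beta^1+s\beta^2+\beta[\mathcal N_1(v)]$. This agrees with the second component of (17). The second equation in (12) holds. By (15),
$$\operatorname{div}J=2WW'\alpha(q^2-\zeta)-I(\varepsilon,s)\chi_0(\sigma),\qquad I(\varepsilon,s):=I[\mathcal N_1(v)]. \tag{18}$$
It remains to solve the scalar equation $I(\varepsilon,s)=0$.

**Step 3: the linearised equation.** The first term on the right of (18) equals
$$2W\,\frac{(J\nu)^2-e^{4a}(W'\partial_\eta\nu)^2}{JW}.$$
At the background, its derivative with respect to $a$ is $O(\eta^2)$. Its derivative with respect to $J$ is the one-form
$$\varpi=4Wq\,d\nu-2W(q^2-\zeta)\,dW .$$
Regard the even analytic background functions $q,\zeta$ as functions of $(W,\nu)$. Then
$$d\varpi=4\Big[q+W(q_W+qq_\nu)-\tfrac12W\zeta_\nu\Big]\,dW\wedge d\nu . \tag{19}$$

In the background $W=w\sin\theta$, and
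$$q=\frac{\langle d\nu,dW\rangle}{|dW|^2},\qquad \zeta=\frac{|d\nu|^2}{|dW|^2}-q^2=\frac{N^2|d\nu|^2}{|dW|^4}\Big(1-\frac{W^2}{w^2}\Big).$$
On the equator $W=w$ and $q=\nu_w$. Differentiating along the equator gives $q_W+qq_\nu=\nu_{ww}$. The formula for $\zeta$ gives $\frac12W\zeta_\nu=N^2\nu_w/|dw|^2$ there. So at $o$ the bracket in (19) equals the nonzero number $\mathcal D$ of (2).

Write $\varpi=\varpi_1d\xi+\varpi_2d\eta$ and define
$$\Phi(\xi,\eta)=\int_0^\xi\varpi_1(\xi',0)\,d\xi'+\int_0^\eta\varpi_2(\xi,\eta')\,d\eta' .$$
The form $\varpi-d\Phi$ has no $d\eta$ component. Its $d\xi$ component is even and vanishes at $\eta=0$. Hence
$$\varpi-d\Phi=\mu\,\eta^2d\xi$$
with $\mu$ analytic. Since $dW\wedge d\nu=2\eta W'\nu_\sigma\,d\xi\wedge d\eta$, comparison with (19) gives
$$\mu(o)=-4\mathcal D\,(W'\nu_\sigma)(o)\ne0 .$$

**Step 4: removing the obstruction.** Let a dot denote the derivative at $(0,0)$ with respect to $\varepsilon$ (case $i=1$) or $s$ (case $i=2$). By (17), $\dot v=v^i+\Lambda D\mathcal N(0)\dot v$. The argument of Step 2 shows that $\dot v$ is smooth, and (16) gives $\|\dot v-v^i\|=O(\delta)$. Thus
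$$\dot\alpha=\partial_\eta(\eta\psi_i)+O(\delta),\qquad \dot a=O(\delta).$$
The linearisation of (18) can be written
$$\operatorname{div}(e^{-\Phi}\dot J)=e^{-\Phi}\big(\mu\eta^2\dot\alpha+O(\eta^2)\dot a-\dot I\chi_0\big).$$

Integrate over $D$. The left side gives zero, because $\dot J$ is supported in the disc of radius $\delta$. On that disc $e^{-\Phi}=1+O(\delta)$, and $\iint\chi_0\,d\xi\,d\eta=\pi$. Hence
$$\pi(1+O(\delta))\,\dot I=-2\mu(o)\iint\eta^2\psi_i\,d\xi\,d\eta+O(\delta^5),$$
that is,
$$\dot I=-\mu(o)\,\delta^4\int_0^1y\,\psi_i^*(y)\,dy+O(\delta^5).$$
For small $\delta$ we therefore have $\partial_sI(0,0)\ne0$. The implicit function theorem gives a $C^1$ function $s(\varepsilon)$ with $s(0)=0$, $s'(0)=O(1)$ and $I(\varepsilon,s(\varepsilon))=0$. Along this curve, (12) holds.

Finally, choose a point of $\{\eta=0\}$ where $\psi_1$ is maximal. There $\psi_2=0$. At that point and at $\varepsilon=0$, the derivatives along the curve are
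$$\frac{d\alpha}{d\varepsilon}=\max\psi_1^*+O(\delta),\qquad \frac{da}{d\varepsilon}=O(\delta).$$
So $e^{-a}\alpha$ has nonzero derivative there when $\delta$ is small. ∎

## 6. Proof of Theorem 2

### 6.1 Solving the field equations

The even analytic function $\xi$ is a power series in $(\sigma,\tau)$ without constant term. So $|\xi|\le C_2(|\sigma|+|\tau|)$ for small complex $(\sigma,\tau)$. Choose $K=2+C_2(C_0+4)$ and apply Proposition 6 with a small $\delta$.

This gives smooth metrics $h_\varepsilon$ on $D$. They are invariant under $z\mapsto-z$ and equal the background metric for $\sigma\ge\delta^2$. Put $\gamma_\varepsilon=h_\varepsilon+X^2d\varphi^2$ in $\mathcal T$ and $\gamma_\varepsilon=\gamma_0$ elsewhere. By Lemma 5, the Einstein tensor in $\mathcal T$ has the form (10).

By (14), $P-P_0$ is smooth in $(\sigma,\xi)$, holomorphic in $|\xi|<b$, and zero for $\sigma\ge\delta^2$. It tends to zero with all derivatives, locally uniformly, as $\varepsilon\to0$. By the choice of $K$, substituting $\xi=\xi(\sigma,\tau)$ gives
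$$N^3X\,(P-P_0)=g_\varepsilon(\sigma,\tau),\qquad g_\varepsilon\in\mathcal G_\delta,\qquad g_\varepsilon\to0 .$$

Let $f^1_\varepsilon$ be given by (8), and put $f_\varepsilon=F(E)+f^1_\varepsilon$. This solves the Vlasov equation for the new metric. By (5), it is nonnegative for small $\varepsilon$. Since $N$ is unchanged, $F(E)$ still has pressure $P_0$. So the meridional pressure of $f_\varepsilon$ is exactly $P$.

Over $\mathcal T$, the function $f_\varepsilon$ depends on $p$ only through $|p_\Pi|^2$ and $L^2$. Its stress tensor $T$ therefore has the algebraic form in (10). Consequently
$$\operatorname{Ein}(\mathbf g)-8\pi T=R_1\,N^2dt^2+R_2\,X^2d\varphi^2$$
for smooth functions $R_1,R_2$ on $D$. The left side is divergence-free, by the Bianchi identity and the Vlasov equation. This says
$$R_1\,\frac{dN}N-R_2\,\frac{dX}X=0 .$$
The forms $dN$ and $dX$ are independent off the equator. So $R_1=R_2=0$ there, and everywhere by continuity. Thus all the Einstein equations hold.

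As in Section 3, we make this modification simultaneously in $n$ tori with axes $\ell_i$. We place them in the interiors of disjoint shells $\{r_i^-\le r\le r_i^+\}$, numbered outwards. This proves properties 1 and 2, and the solution is invariant under $\Gamma$.

### 6.2 The isometry group

Let $\varepsilon\ne0$. On the equator of the $i$-th torus, $\partial_\eta$ is a multiple of $\partial_\theta$, and $h(\partial_\eta,\partial_\eta)=e^{-2\nu-2a}\alpha^2$. By Proposition 6, the $i$-th shell contains a sphere $S_i=\{r=r_i\}$ whose induced metric
$$h_{\theta\theta}\,d\theta^2+r_i^2\sin^2\theta\,d\varphi^2$$
has $h_{\theta\theta}\ne r_i^2$ at the equator. Its Gauss curvature is $1/h_{\theta\theta}$ at the equator and $1/r_i^2$ near the poles. So the curvature is not constant.

Where the curvature has nonzero gradient, a Killing field of $S_i$ must be a function times $\partial_\varphi$. The Killing equation forces that function to be locally constant. A Killing field is determined by its restriction to an open set, so the Killing fields of $S_i$ are the multiples of $\partial_\varphi$. Every isometry of $S_i$ therefore permutes the two poles.

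Let $\iota$ be an isometry of $\gamma_\varepsilon$ preserving $N$. Since $N$ is strictly increasing, $\iota$ preserves $r$ and fixes the origin. An isometry of a connected manifold is determined by its 1-jet at a point. Hence $\iota$ agrees with some $O\in O(3)$ on $\{r\le r_1^-\}$.

Suppose inductively that $\iota=O$ on $\{r\le r_i^-\}$. In the $i$-th shell, $\gamma_\varepsilon=\gamma_0$ near $\ell_i$. So the two segments of $\ell_i$ in this shell are the geodesics normal to $S_i$ at its poles, and $\iota$ permutes them. Looking at their endpoints on $\{r=r_i^-\}$ gives $O\ell_i=\ell_i$.

It follows that $O$ is an isometry of $\gamma_\varepsilon$ on $\{r\le r_{i+1}^-\}$, where $r_{n+1}^-=\infty$. Hence $\iota=O$ there too. By induction, $\iota=O\in\Gamma$.

### 6.3 Killing fields

Suppose two of the lines are distinct, so that $\Gamma$ is finite. Let $Z$ be a Killing field of the spacetime. The region $r>r_*$ is Schwarzschild with positive mass. So for some constant $c$, the field $Z'=Z-c\,\partial_t$ is an infinitesimal rotation in that region.

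There $Z'$ is invariant under time translations and under $t\mapsto-t$. These maps are global isometries, so by unique continuation of Killing fields the invariance holds everywhere. Thus $Z'$ is independent of $t$ and tangent to the slices. It is therefore a Killing field of $\gamma_\varepsilon$ with $Z'N=0$.

Its flow is complete, since it is tangent to the spheres $r=\text{const}$. By §6.2, the flow lies in the finite group $\Gamma$. Hence $Z'=0$ and $Z=c\,\partial_t$. ∎
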